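\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Derivation of Newton's Law of Viscosity from Nonequilibrium Langevin Dynamics}
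\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Newton's law of viscosity for the steady state of a dilute gas in a linear incompressible flow. The particles collide through a short-range repulsive force and are coupled to a Langevin thermostat. The potential energy of each particle is capped at an arbitrary level, which leaves binary collisions unchanged. We let time go to infinity at a fixed number of particles, then take the Boltzmann--Grad limit, and then let the strain rate go to zero. The stress is linear in the strain rate to first order, with a coefficient determined by the linearized Boltzmann--Fokker--Planck operator. The collision frequency and the friction are arbitrary, and as the friction vanishes the coefficient converges to the Chapman--Enskog viscosity.
\end{abstract}
\maketitle

\section{Introduction}

Continuum models of fluids require a relation between the stress and the velocity gradient $A$. Nonequilibrium molecular dynamics computes this relation by deforming a periodic cell with the flow, removing heat with a thermostat, and averaging the stress over a long time~\cite{EM}. Dobson, Legoll, Leli\`evre and Stoltz~\cite{DLLS} proposed a Langevin dynamics for this purpose. They derived it for one particle in an ideal gas, applied it to a fluid of many interacting particles, and observed numerically that the steady shear stress is proportional to the shear rate. Our goal is to prove such a law as the number $N$ of particles goes to infinity, and to show that for a dilute gas it yields the viscosity predicted by kinetic theory.

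For fixed $N$ these dynamics are well understood. Dobson and Geraldo~\cite{DG} proved convergence to a periodic state for planar flows, and Joubaud and Stoltz~\cite{JS} established linear response for a related forcing; see~\cite{Bl} for a review. Those estimates depend on $N$. In the opposite order of limits, Lanford's derivation of the Boltzmann equation~\cite{La,GST} has been extended to the lifespan of regular solutions, for hard spheres by Deng, Hani and Ma~\cite{DHM} and for short-range potentials in~\cite{OA,DJW}. Equilibrium correlations were treated for long times in~\cite{BGSS}. These theorems need no thermostat, but they concern times that are bounded or grow slowly with $N$, so they do not reach the steady state of the particle system. Stationary states have been handled for a one-dimensional model with random collisions~\cite{CP} and for the Lorentz gas, whose moving particles do not interact~\cite{BNPP}. A Green--Kubo viscosity was constructed for two disks in~\cite{BS}. We are not aware of a published derivation of the Chapman--Enskog viscosity from the steady state of a large system with Newtonian collisions.

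With unit mass and temperature, and with $p_i$ the velocity relative to the flow, we study
\begin{equation}\label{neld}
\begin{split}
dq_i&=(p_i+Aq_i)\,dt,\\
dp_i&=(-\nabla_{q_i}U-Ap_i-\gamma p_i)\,dt+\sqrt{2\gamma}\,dW_i,
\end{split}
\qquad i=1,\dots,N,
\end{equation}
where $\tr A=0$, $\gamma>0$, and the $W_i$ are independent standard Brownian motions. When $A^2=0$, as in shear flow, this is the many-particle dynamics of~\cite[Section 3]{DLLS}, written for $p_i=V_i-Aq_i$. For general $A$ it is the SLLOD dynamics with a Langevin thermostat. The range $\eps$ of the potential $U$ satisfies $N\eps^{d-1}=\alpha$, with $\alpha>0$ arbitrary. We prove that the time-averaged pressure tensor per particle satisfies
\begin{equation}\label{newton}
\overline\Pi=\Id-\eta_\gamma\,(A+A^T)+o(|A|),
\end{equation}
where the remainder is uniform in all sufficiently large $N$ and averaging times (Theorem~\ref{thm:main}). As $\gamma\to0$, $\eta_\gamma$ increases to the Chapman--Enskog viscosity.

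The proof has two ingredients. The first is a bound of order $|A|^2N$ on the entropy of the steady state. The thermostat dissipates only the entropy of the velocities, and the usual ways of transferring this control to the positions fail because $\nabla^2U$ is of order $\eps^{-2}$. We use the second derivative in time of a Wasserstein distance, a method introduced by Lu~\cite{Lu} for convex potentials. Our potential is far from convex. What replaces convexity is that the optimal map between exchangeable laws never reverses the relative position of two particles, so that repulsive forces contribute with the right sign, up to a small error.

The second ingredient is molecular chaos, to first order in $A$, over a time step slightly shorter than $|A|$. On such a step the noise randomizes impact parameters, which determines the rate of binary collisions and makes triple collisions negligible. The remaining events are so unlikely at equilibrium that the entropy bound excludes them, with a logarithm to spare. The use of noise and entropy in a Newtonian system goes back to~\cite{OVY}, and noise is used to obtain kinetic limits in~\cite{Re,HR}. Linearization by an entropy bound is the method of~\cite{BGL}. Our cluster estimate adapts the integration over successive mergers in~\cite{BGSS2}.

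The model and the convergence result are given in Section~\ref{sec:model}. Section~\ref{sec:cons} draws the consequences for viscosity computations and states the limitations of the result. The proofs are in the appendices.

\section{Model for a dilute gas in a background flow}\label{sec:model}

\subsection{The particle system}
Let $d\ge2$ and $A=sA_0$, where $s>0$ and $A_0$ is traceless with operator norm $1$. Let $\Lambda\subset\RR^d$ be a lattice of unit covolume. At time $t$ the particles lie in the torus $\RR^d/e^{tA}\Lambda$. We assume that the cell does not degenerate:
\begin{equation}\label{H}\tag{H}
\text{the lattices $e^{\tau A_0}\Lambda$, $\tau\ge0$, have basis matrices in a compact subset of $SL_d(\RR)$.}
\end{equation}
This holds for the Lees--Edwards conditions in shear flow~\cite{LE}, for the Kraynik--Reinelt conditions in planar elongation~\cite{KR}, and for their three-dimensional extensions~\cite{Do}. We write $L_t$ for such a basis of $e^{tA}\Lambda$, chosen measurably in $t$.

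Let $\phi\in C^\infty(\RR^d)$ be radial, nonincreasing in $|x|$, positive for $|x|<1$ and zero for $|x|\ge1$. Let $\Psi$ be smooth and nondecreasing on $[0,\infty)$, equal to the identity on $[0,K_0]$ for some $K_0\ge\phi(0)$, and constant near infinity. With $q_{ij}=q_i-q_j$ the shortest periodic difference, we set
\begin{equation}\label{U}
U(q)=\frac12\sum_{i}\Psi\Big(\sum_{j\ne i}\phi(q_{ij}/\eps)\Big),\qquad N\eps^{d-1}=\alpha .
\end{equation}
This is the pair potential $\phi$ unless some particle has an inner sum above $K_0$, and $K_0$ may be as large as we please. The forces are central and repulsive:
\[
-\nabla_{q_i}U=\sum_{j\ne i}c_{ij}q_{ij},\qquad c_{ij}=c_{ji}\ge0,\qquad c_{ij}=0\ \text{ if }|q_{ij}|\ge\eps .
\]
The Irving--Kirkwood pressure tensor per particle and the virial are
\[
\Pi=\frac1N\Big(\sum_ip_i\otimes p_i+\sum_{i<j}c_{ij}\,q_{ij}\otimes q_{ij}\Big),\qquad \cV=\sum_{i<j}c_{ij}|q_{ij}|^2 .
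\]
The cap $\Psi$ enters our estimates only through the following bound.

\begin{lemma}\label{lem:cap}
Let $N_c$ be the number of particles that have another particle at distance less than $\eps$. Then $U+\cV\le CN_c$, with $C$ depending only on $d,\phi,\Psi$.
\end{lemma}
\begin{proof}
The bound on $U$ is clear. Call $i$ unsaturated if $\Psi'$ is nonzero at its inner sum in~\eqref{U}. If a ball of diameter $\eps/2$ contains $k$ particles, each has an inner sum at least $(k-1)\phi(e_1/2)$. Hence any ball of radius $\eps$ contains at most $C$ unsaturated particles. The quantity $c_{ij}|q_{ij}|^2$ is bounded, and it vanishes unless $|q_{ij}|<\eps$ and one of $i,j$ is unsaturated. There are at most $CN_c$ such pairs.
\end{proof}

Let $M$ be the standard Gaussian density on $\RR^d$. The \emph{ideal gas} is the law with independent uniform positions and independent momenta of law $M$. We start~\eqref{neld} from the ideal gas; Corollary~\ref{cor:ss} removes this choice. We write $\langle\cdot\rangle=T^{-1}\int_0^T\cdot\,dt$ and $\overline\Pi=\langle\EE\Pi\rangle$, and we let $\bar f$ be the time average of the momentum density of one particle.

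\subsection{The linearized collision operator}
Take two momenta $p,p_*$, put $w=p-p_*$, and let $\omega\in\Sph$ satisfy $w\cdot\omega<0$. In units of the range, the relative position in a collision solves $\ddot x=-2\nabla\phi(x)$ with $x(0)=\omega$ and $\dot x(0)=w$. If $w$ is not parallel to $\omega$, the angular momentum $\ell$ is nonzero and $\frac12\frac{d^2}{dt^2}|x|^2\ge|\dot x|^2\ge\ell^2$ in the unit ball. The trajectory therefore leaves the ball transversally in finite time. Let $p',p_*'$ be the outgoing momenta, and define
\[
[g]=g(p')+g(p'_*)-g(p)-g(p_*),\qquad d\nu=M(p)M(p_*)(w\cdot\omega)_-\,d\omega\,dp\,dp_*,
\]
\[
\cL g(p)=\iint[g]\,(w\cdot\omega)_-M(p_*)\,d\omega\,dp_*,\qquad \cD(g,h)=\frac14\int[g][h]\,d\nu .
\]
The classical symmetry of $\nu$ between incoming and outgoing momenta (see~\cite{CIP}) gives
\[
\int h\,\cL g\,M\,dp=-\cD(g,h),\qquad \int\cL g\,M\,dp=0 .
\]
If $g$ is bounded and continuous, then $\cL g$ is continuous, as one sees by integrating in $w$ in place of $p_*$, and $|\cL g|\le C\|g\|_\infty(1+|p|)$.

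Let $H^1(M)$ be the Gaussian Sobolev space. It embeds compactly in $L^2(M)$, and $\int|p|^2g^2M\le C\|g\|^2_{H^1(M)}$, so $\cD$ is bounded on it. By the Lax--Milgram lemma there is a unique $\chi\in H^1(M)$ with $\int\chi M=0$ and
\begin{equation}\label{cell}
\gamma\int\nabla\chi\cdot\nabla g\,M+\alpha\,\cD(\chi,g)=-\int(p\cdot A_0p)\,g\,M\qquad\text{for all }g\in H^1(M).
\end{equation}
With $b(p)=(e_1\cdot p)(e_2\cdot p)$, define for $\gamma\ge0$
\begin{equation}\label{eta}
\eta_\gamma=\sup_{g\in H^1(M)}\Big\{2\int b\,g\,M-\gamma\int|\nabla g|^2M-\alpha\,\cD(g,g)\Big\}>0 .
\end{equation}
The number $\eta_0$ is the Chapman--Enskog viscosity of the potential $\phi$, divided by the pressure, in its variational form~\cite{CC}. For $\gamma>0$ the tensor $\int\chi\,p\otimes p\,M$ is a linear function of the traceless matrix $A_0+A_0^T$, and this function commutes with orthogonal conjugation. It is thus a multiple of $A_0+A_0^T$. Taking $A_0=e_1\otimes e_2$ identifies the multiple:
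\begin{equation}\label{iso}
\int\chi\,p\otimes p\,M\,dp=-\eta_\gamma(A_0+A_0^T).
\end{equation}

\subsection{Convergence result}

\begin{theorem}\label{thm:main}
Fix $d\ge2$, $\alpha>0$, $\gamma>0$, the functions $\phi,\Psi$, and a pair $(A_0,\Lambda)$ satisfying~\eqref{H}. For the dynamics~\eqref{neld} with $A=sA_0$ and the potential~\eqref{U},
\begin{gather}
\lim_{s\to0}\ \limsup_{N,T\to\infty}\ \frac1s\,\big|\overline\Pi-\Id+\eta_\gamma(A+A^T)\big|=0,\label{main1}\\
\lim_{s\to0}\ \limsup_{N,T\to\infty}\ \frac1s\int(1+|p|^2)\,\big|\bar f-(1+s\chi)M\big|\,dp=0 .\label{main2}
\end{gather}
No relation between $N$ and $T$ is imposed.
\end{theorem}

The theorem is proved in Appendices~\ref{app:outline}--\ref{app:coupling}.

\section{Consequences for the computation of viscosity}\label{sec:cons}

\subsection{Steady state and weak thermostat}
Since $T$ is unrestricted, we may let it go to infinity first. The next two statements are proved in Appendix~\ref{app:ss}.

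\begin{corollary}\label{cor:ss}
For each $N$, let the initial law be arbitrary with $\EE|p|^2<\infty$. Then~\eqref{main1} and~\eqref{main2} hold with $\limsup_{N\to\infty}\limsup_{T\to\infty}$ in place of the joint upper limit. If $e^{tA}\Lambda$ is periodic in $t$ and $s$ is small, then $\overline\Pi$ converges as $T\to\infty$ to the mean, over one period, of the pressure tensor in the unique periodic steady state with finite second moments.
\end{corollary}

\begin{corollary}\label{cor:ce}
The coefficient $\eta_\gamma$ increases to $\eta_0$ as $\gamma\downarrow0$, and $\eta_0<\infty$. In particular, for shear flow $A=s\,e_1\otimes e_2$ with Lees--Edwards boundary conditions,
\[
\lim_{\gamma\to0}\ \lim_{s\to0}\ \limsup_{N\to\infty}\ \lim_{T\to\infty}\Big|\frac{\overline\Pi_{12}}{s}+\eta_0\Big|=0 .
\]
\end{corollary}

Thus the procedure of~\cite{DLLS} is consistent for a dilute gas. All admissible flows give the same coefficient, and~\eqref{eta} describes the bias due to the thermostat exactly.

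\subsection{Limitations}
The result is of first order in the strain rate: we do not identify the stress at fixed $s$. The gas is dilute and the forces are repulsive, whereas the simulations in~\cite{DLLS} concern a Lennard-Jones liquid. The cell contains an arbitrary but fixed number of mean free paths, and the thermostat is removed last. Finally, we do not know how to remove the cap in~\eqref{U}. At fixed $N$ and infinite time, the system can form strongly compressed chains that wrap around the cell. Lemma~\ref{lem:cap} is what prevents a few such particles from carrying a macroscopic stress.

\appendix

\section{Convergence in the small strain rate limit}\label{app:outline}

We reduce Theorem~\ref{thm:main} to two propositions. From now on $s\le s_0$, with $s_0\le\gamma/4$ small. Constants $C$ may depend on the fixed data of the theorem and on a test function $g$, but not on $s,N,T,t$. We write $o(1)$ for a term that tends to zero as $N,T\to\infty$ at fixed $s$.

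Let $F_t$ be the density of the system at time $t$, and set
\[
H(t)=\int F_t\log\frac{F_t}{M^{\otimes N}},\qquad I(t)=\int F_t\Big|\nabla_p\log\frac{F_t}{M^{\otimes N}}\Big|^2 .
\]

\begin{proposition}\label{prop:ent}
For $T\ge3$ and $N$ large,
\[
\langle H\rangle+\langle I\rangle\le CN\Big(s^2+\frac1T+\frac1{|\log\eps|}\Big),\qquad \langle\EE\cV\rangle\le\frac{CN}{|\log\eps|},\qquad\langle\EE|p|^2\rangle\le CN .
\]
\end{proposition}

Let $\cO=\gamma(\Delta-p\cdot\nabla)-Ap\cdot\nabla$ be the generator of the momentum of a free particle, and let $P_u=e^{u\cO}$.

\begin{proposition}\label{prop:chaos}
Let $g\in C_c^\infty(\RR^d)$, $\delta=s|\log s|^{-1/2}$, and
\[
\psi_s=\frac1\delta\int_0^\delta P_u\big(\cO g+\alpha\,\cL P_{\delta-u}g\big)\,du .
\]
Then $\big|\int\psi_s\bar f\,dp\big|\le Cs|\log s|^{-1/2}+o(1)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a countable subset of $C_c^\infty$ that is dense in $H^1(M)$. Let $s_k\to0$. Let $N_k,T_k$ be so large that $1/T_k$, $1/|\log\eps|$, and the terms $o(1)$ of Proposition~\ref{prop:chaos} for the first $k$ functions of the set are at most $s_k^2$. It suffices to prove that the quantities in~\eqref{main1} and~\eqref{main2} tend to zero along every such sequence.

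Put $\chi_k=2s_k^{-1}\big((\bar f/M)^{1/2}-1\big)$, so that
\begin{equation}\label{expand}
\bar f=M\big(1+s_k\chi_k+\tfrac14s_k^2\chi_k^2\big).
\end{equation}
By exchangeability and convexity, the Fisher information of $\bar f$ relative to $M$ is at most $\langle I\rangle/N\le Cs_k^2$. The Gaussian logarithmic Sobolev inequality gives the same bound for its relative entropy, and hence for $\int(\sqrt{\bar f}-\sqrt M)^2$. So $\chi_k$ is bounded in $H^1(M)$. Along a subsequence it converges to some $\chi_*$, weakly in $H^1(M)$ and strongly in $L^2(M)$. As $\int(1+|p|^2)\chi_k^2M$ is bounded, \eqref{expand} gives
\begin{equation}\label{L1}
\int(1+|p|^2)\,\big|s_k^{-1}(\bar f-M)-\chi_*M\big|\,dp\to0 .
\end{equation}
In particular $\int\chi_*M=0$.

We have $\|P_ug-g\|_\infty\le Cu$. Hence $|\psi_s|\le C(1+|p|)$, and $\psi_s\to\gamma(\Delta-p\cdot\nabla)g+\alpha\cL g$ pointwise as $s\to0$. The free dynamics sends $M$ to a centered Gaussian $M_u$ with covariance $\Id+O(su)$. Therefore
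\[
\int\psi_sM=\int\cO g\,M+O(s\delta)=-s\int(p\cdot A_0p)\,g\,M+O(s\delta).
\]
Divide the estimate of Proposition~\ref{prop:chaos} by $s_k$ and use~\eqref{L1}. This shows that $\chi_*$ satisfies~\eqref{cell} for all $g$ in the dense set. Thus $\chi_*=\chi$, the whole sequence converges, and~\eqref{main2} follows. Since $|\overline\Pi-\int p\otimes p\,\bar f|\le\langle\EE\cV\rangle/N\le Cs_k^2$, \eqref{main1} follows from~\eqref{iso}.
\end{proof}

We will use the entropy inequality in the following form. If $\PP$ has relative entropy $H$ with respect to $\PP'$, then for any random variables $Z_1,\dots,Z_J$ with finite exponential moments under $\PP'$,
\begin{equation}\label{entineq}
\EE\max_j\big(Z_j-\log\EE'e^{Z_j}\big)\le H+\log J .
\end{equation}

\section{The entropy is of second order in the strain rate}\label{app:entropy}

In this section we prove Proposition~\ref{prop:ent}. Here $q,p$ are vectors of dimension $n=dN$, on which $A$ acts particle by particle.

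For fixed $N$, the noise is additive and the drift has bounded derivatives of all orders and divergence $-\gamma n$. So $F_t=e^{\gamma nt}\,\EE[F_0\circ\Phi_t^{-1}]$, where $\Phi_t$ is the stochastic flow. This formula shows that $F_t$ is smooth and exchangeable. Locally uniformly in time, it also gives a Gaussian lower bound in $p$ for $F_t$, and Gaussian upper bounds for $F_t$, its derivatives and $|\nabla F_t|^2/F_t$. These bounds justify the computations below.

\subsection{Entropy production}
The Fokker--Planck equation gives
\[
\frac d{dt}(H+\EE U)=-\gamma I-\EE\Big[p\cdot Ap+\sum_{i<j}c_{ij}\,q_{ij}\cdot Aq_{ij}\Big].
\]
Let $\vartheta=\nabla_p\log(F_t/M^{\otimes N})$. Integration by parts gives $\EE[\vartheta\cdot p]=\EE|p|^2-n$ and, since $\tr A=0$, $\EE[\vartheta\cdot Ap]=\EE[p\cdot Ap]$. Hence
\begin{equation}\label{mom}
\EE|p|^2\le2n+I,\qquad|\EE[p\cdot Ap]|\le sI^{1/2}(2n+I)^{1/2}\le\tfrac\gamma2I+Cs^2N,
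\end{equation}
and therefore
\begin{equation}\label{prod}
\frac d{dt}(H+\EE U)+\frac\gamma2I\le Cs^2N+s\,\EE\cV .
\end{equation}

\subsection{Entropy of the positions}
Let $\rho_t(q)$ be the position marginal of $F_t$. Write $H=H_q+H_p$, where $H_q=\int\rho\log\rho$. Let $v(q)$ and $\Theta(q)$ be the conditional mean and covariance of $p$ given $q$. The Gaussian law minimizes relative entropy for given mean and covariance. Together with the logarithmic Sobolev inequality, this gives
\begin{equation}\label{Hp}
\frac12\int\big(|v|^2+\tr\Theta-n-\log\det\Theta\big)\rho\le H_p\le\frac I2 .
\end{equation}
With $D_t=\partial_t+(v+Aq)\cdot\nabla$, the first two moment equations read
\begin{equation}\label{moments}
\partial_t\rho+\dv\big(\rho(v+Aq)\big)=0,\qquad D_tv=-\rho^{-1}\dv(\rho\Theta)-\nabla U-Av-\gamma v .
\end{equation}

We need two facts about optimal transport. First, let $\rho$ be a smooth positive probability density on a flat torus of unit volume. The optimal map from $\rho$ to the uniform law, for the squared distance, is $q\mapsto q-\xi(q)$ with $\xi=\nabla\varphi$. The function $\varphi$ is smooth, periodic and unique up to a constant, and $G=\Id-\nabla^2\varphi$ satisfies $G>0$ and $\det G=\rho$~\cite{CE,CL}. Second, the logarithmic Sobolev inequality on the circle tensorizes and implies Talagrand's inequality~\cite{OV}. By~\eqref{H} this gives, uniformly in $N$ and $t$,
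\begin{equation}\label{tal}
D(t):=\frac12W_2^2(\rho_t,1)=\frac12\int|\xi|^2\rho\le CH_q .
\end{equation}
Also $D\le CN$, by the bound on the diameter.

\begin{lemma}\label{lem:swap}
For every configuration, $-\xi\cdot\nabla U\le\cV$.
\end{lemma}
\begin{proof}
By uniqueness, the convex function $|q|^2/2-\varphi(q)$ on $\RR^{n}$ is invariant under permutations of the particles. Let $y=q-\xi$ be its gradient. Given $i,j$, lift $q$ to $\RR^n$ so that $q_i-q_j=q_{ij}$. Monotonicity of $y$ between $q$ and the configuration with $i$ and $j$ exchanged gives $(y_i-y_j)\cdot q_{ij}\ge0$. That is, $(\xi_i-\xi_j)\cdot q_{ij}\le|q_{ij}|^2$. Since $c_{ij}\ge0$,
\[
-\xi\cdot\nabla U=\sum_{i<j}c_{ij}\,q_{ij}\cdot(\xi_i-\xi_j)\le\cV .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ot}
In the sense of distributions, $D''+\gamma D'\le4H_p-\frac12H_q+\EE\cV$.
\end{lemma}
\begin{proof}
We follow the acceleration argument of~\cite[Section 4]{Lu}. Fix $t$. Let $X_h$ be the flow of $v+Aq$ from time $t$ to time $t+h$, and put $\zeta_h=X_h-e^{hA}(q-\xi)$. The map $X_h$ sends $\rho_t$ to $\rho_{t+h}$, and $e^{hA}(q-\xi)$ sends $\rho_t$ to the uniform law on the torus at time $t+h$. So
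\[
D(t+h)\le\widetilde D(h):=\frac12\int|\zeta_h|^2\rho_t,
\]
with equality at $h=0$. At $h=0$, \eqref{moments} gives
\[
\zeta=\xi,\qquad\zeta'=v+A\xi,\qquad\zeta''=-\rho^{-1}\dv(\rho\Theta)-\nabla U-\gamma v+A^2\xi .
\]
After an integration by parts,
\[
(\widetilde D''+\gamma\widetilde D')(0)=\int\Big(|v+A\xi|^2+\xi\cdot(A^2+\gamma A)\xi+\tr\big(\Theta(\Id-G)\big)-\xi\cdot\nabla U\Big)\rho .
\]
The matrix $\Theta G$ has positive eigenvalues, so $\tr(\Theta G)\ge n+\log\det\Theta+\log\rho$. By~\eqref{Hp}, \eqref{tal} and Lemma~\ref{lem:swap}, the right side is at most $4H_p-H_q+CsH_q+\EE\cV$. For $s_0$ small it is at most the continuous function $r=4H_p-\frac12H_q+\EE\cV$.

Let $D_1$ solve $D_1''+\gamma D_1'=r$. In the variable $\theta=e^{-\gamma t}$ we have $\partial_t^2+\gamma\partial_t=\gamma^2\theta^2\partial_\theta^2$. The continuous function $D-D_1$ is touched from above, at each point, by a $C^2$ function whose second derivative in $\theta$ is nonpositive there. So $D-D_1$ is concave in $\theta$, which proves the claim.
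\end{proof}

\subsection{Conclusion of the proof}
Test Lemma~\ref{lem:ot} against a cutoff that is supported in $(0,T)$, equals $1$ on $[1,T-1]$, and has bounded first and second derivatives. Using $D\le CN$ and~\eqref{Hp}, we obtain
\[
\int_1^{T-1}H\,dt\le C\int_0^T(I+\EE\cV)\,dt+CN .
\]
By~\eqref{prod} and Lemma~\ref{lem:cap}, $H$ increases by at most $CN$ over a time at most $1$. As $H(0)=0$, the integral on the left can be extended to $[0,T]$ after changing $C$. Integrating~\eqref{prod} then gives
\begin{equation}\label{almost}
\langle H\rangle+\langle I\rangle\le CN(s^2+1/T)+C\langle\EE\cV\rangle .
\end{equation}

Let $N_c'$ count the particles that are at distance less than $\eps$ from a particle of smaller index. The remaining particles are at least $\eps$ apart, so at most $C$ of them are neighbors of any one particle. Thus $N_c\le CN_c'$. In the ideal gas, each particle is counted in $N_c'$ with probability at most $CN\eps^d=C\alpha\eps$, conditionally on the earlier ones. Hence $\log\EE'e^{aN_c'}\le CN\eps e^a$ for $a>0$. By~\eqref{entineq} and Lemma~\ref{lem:cap},
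\[
\EE\cV\le\frac Ca\,(H+N\eps e^a).
\]
With $a$ a large constant, the term $\langle H\rangle$ is absorbed in~\eqref{almost}, so that $\langle H\rangle\le CN$. With $a=\frac12|\log\eps|$ we then get $\langle\EE\cV\rangle\le CN/|\log\eps|$. Now~\eqref{almost} and~\eqref{mom} give Proposition~\ref{prop:ent}. \qed

\section{Large clusters are rare in the ideal gas}\label{app:clusters}

Consider an interval $[t,t+\delta]$, and let $u\in[0,\delta]$ be the time elapsed since $t$. We identify the cell with $\XX=\RR^d/\ZZ^d$ by the volume-preserving change of variables $q=e^{uA}L_tx$. Translating a set of particles that interacts with no other particle by a vector in $\XX$ translates its whole trajectory and leaves its momenta unchanged.

Two particles are \emph{in contact} when $|q_{ij}|\le\eps$. The \emph{clusters} are the connected components of the graph of all contacts during the interval. A cluster moves exactly as it would alone, with the same noise. We let $\tau_i$ be the time of the first contact of particle $i$.

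We repeatedly use the following change of variables. Take two paths with $\dot q=p+Aq$ and continuous momenta, and translate the first by $a\in\XX$. The condition $q_{ij}(u)=\eps\omega$ determines $a$ as a $C^1$ function of $(u,\omega)\in[0,\delta]\times\Sph$, with Jacobian
\begin{equation}\label{jac}
\eps^{d-1}\,\big|\big(p_i(u)-p_j(u)+\eps A\omega\big)\cdot\omega\big| .
\end{equation}
By Sard's lemma, tangential contacts occur only for a null set of $a$.

\begin{lemma}\label{lem:cluster}
Let $\eps\le\delta\le1$ and $n\ge2$. Start $n$ particles from the ideal gas at time $t$, and let $\mathsf C_n$ be the event that they form one cluster. Then
\begin{equation}\label{cl1}
\frac{N^{n-1}}{n!}\,\PP'(\mathsf C_n)\le(C\delta)^{n-1}.
\end{equation}
If $n\in\{2,3\}$, $R>0$ and $S\subset[0,\delta]\times\XX$ is measurable, then
\begin{equation}\label{cl2}
N^{n-1}\,\PP'\big(\mathsf C_n,\ \exists i:\ |p_i(0)|>R\text{ or }(\tau_i,x_i(\tau_i))\in S\big)\le C\big(|S|+\eps+e^{-R^2/8}\big).
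\end{equation}
\end{lemma}

\begin{proof}
Let $\cP$ be a partition of the particles into blocks. In the $\cP$-dynamics each block evolves alone. Its energy is $\cH_\cP=|p|^2/2+\sum_{B\in\cP}U(q_B)$. For $0\le\theta\le1/4$, the generator applied to $e^{\theta\cH_\cP}$ is at most
\begin{equation}\label{lyap}
\theta e^{\theta\cH_\cP}\big(s|p|^2+Csn+\gamma dn-\gamma(1-\theta)|p|^2\big)\le C_1n\,e^{\theta\cH_\cP},
\end{equation}
by Lemma~\ref{lem:cap}.

Suppose that $\cP$ has $k+1$ blocks, and start the true dynamics from a state $z$ at time $u$. Let $\mathsf p_\cP(u,z)$ be the probability that no two blocks are in contact at time $u$ and that contacts connect all the blocks by time $\delta$. Let $V_\cP(u,z)$ be the average of $\mathsf p_\cP(u,z)$ over independent uniform translations of the blocks. We claim that
\begin{equation}\label{claim}
V_\cP(u,z)\le\frac{\big(C_2n^2\eps^{d-1}(\delta-u)\big)^k}{k!}\exp\Big(C_1n(\delta-u)+\frac k{4n}\cH_\cP(z)\Big).
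\end{equation}

This is clear for $k=0$. For $k\ge1$, the system follows the $\cP$-dynamics until the first contact between different blocks. The relative translations of two distinct pairs of blocks are independent, so almost surely this contact involves only one pair $B,B'$. Let $\cP'$ be the partition obtained by merging them. Apply the strong Markov property at this time. For fixed noise, sum over the touching particles $i\in B$, $j\in B'$, and replace the relative translation of $B$ and $B'$ by the time $u'$ and the direction $\omega$ of the contact, using~\eqref{jac}. The translations of the blocks of $\cP'$ remain to be integrated, and they produce $V_{\cP'}$. Thus
\[
V_\cP(u,z)\le\eps^{d-1}\,\EE\int_u^\delta\sum_{i<j}\int\big(|p_i(u')-p_j(u')|+1\big)\,V_{\cP'}(u',z')\,d\omega\,du' .
\]
Here the expectation refers to the $\cP$-dynamics, the sum is over pairs in different blocks, and $z'$ is the state at time $u'$ with $B$ translated into contact with $B'$. We retain only those $\omega$ for which all distances between $B$ and $B'$ are at least $\eps$, as they are at a first contact. Then $\cH_{\cP'}(z')$ equals the value of $\cH_\cP$ at time $u'$. Moreover
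\[
|\Sph|\sum_{i<j}(|p_i-p_j|+1)\le Cn^2\big(1+(\cH_\cP/n)^{1/2}\big)\le C_2n^2e^{\cH_\cP/(4n)} .
\]
The induction hypothesis and~\eqref{lyap} with $\theta=k/(4n)$ give~\eqref{claim}.

Now decompose $\mathsf C_n$ according to the partition $\cP$ into connected components at time $0$. If $\cP$ has $k+1$ blocks, the initial contact graph contains a forest with $m=n-1-k$ edges that spans each block. There are at most $n^{2m}/m!$ such forests, and each is present with probability at most $(C\eps^d)^m$. The initial law, and the event that each block is connected, are invariant under translations of the blocks. Using~\eqref{claim} and $U\le Cn$, we get
\begin{equation}\label{sum}
\PP'(\mathsf C_n)\le C^n\,\EE'\big[e^{|p|^2/8}\big]\sum_{k+m=n-1}\frac{(n^2\eps^{d})^m}{m!}\,\frac{(n^2\eps^{d-1}\delta)^k}{k!}\le\frac{\big(Cn^2\eps^{d-1}\delta\big)^{n-1}}{(n-1)!} .
\end{equation}
Stirling's formula and $N\eps^{d-1}=\alpha$ give~\eqref{cl1}.

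Let $n\le3$. Inserting $\one\{\max_i|p_i|>R\}$ in the expectation in~\eqref{sum} gives the term $e^{-R^2/8}$ of~\eqref{cl2}. The terms with $m\ge1$, which account for initial contacts, give the term $\eps$. Without initial contacts, each $\tau_i$ is one of the $n-1$ merging times. Restrict the corresponding integral over $u'$ in the recursion to a set $J$. This shows that the probability of $\mathsf C_n$ and $\tau_i\in J$, with no initial contact, is at most $C\eps^{(d-1)(n-1)}|J|$. By invariance under a common translation, $x_i(\tau_i)$ is uniform given $\tau_i$ and these events. This gives the term $|S|$.
\end{proof}

\section{Coupling the interacting process to free motion}\label{app:coupling}

In this section we prove Proposition~\ref{prop:chaos}. We take
\[
\delta=s|\log s|^{-1/2},\qquad\delta'=s^3,\qquad R=s^{-2}.
\]
Choose $t$ uniformly in $[0,T]$, independently of the process, and use the notation of Appendix~\ref{app:clusters}. Let $\PP$ be the joint law of $t$, the state at time $t$, and the subsequent noise. Let $\PP'$ be the same law with the state replaced by an ideal gas. The relative entropy of $\PP$ with respect to $\PP'$ is
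\begin{equation}\label{pathent}
\langle H\rangle\le N(Cs^2+o(1)).
\end{equation}
We write $\EE_0,\PP_0$ for conditioning on $t$ and on the initial states $z_i=(x_i(0),p_i(0))$.

The \emph{free path} $(x_i^0,p_i^0)$ starts from $z_i$ and solves~\eqref{neld} with $U=0$ and the same noise $W_i$. Under $\PP_0$ the free paths are independent. Put
\[
Y=\sum_i\big(g(p_i(\delta))-g(p_i^0(\delta))\big).
\]
The mean of $g(p_i(\delta))-g(p_i(0))$ is $O(1/T)$, because $t$ is uniform. Therefore
\begin{equation}\label{balance}
\frac{\EE Y}N=-\int_0^\delta\!\!\int\bar f\,P_u\cO g\,dp\,du+o(1).
\end{equation}
We now compute $\EE Y$ in a second way.

\subsection{The smoothed density}
Call particle $i$ \emph{slow} if $|p_i(0)|\le R$. Let $k_u(z;x,p)$ be the transition density of a free path, which is a periodized nondegenerate Gaussian. For $u\in[\delta',\delta]$ and slow $z$, this density and its first derivatives in $(u,x,p)$ are bounded by $C_se^{-c_s|p|^2}$, uniformly in $t$. It depends continuously on $L_t$ and $z$. For such $u$ define
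\[
\pi_u=\frac1N\sum_{i\text{ slow}}k_u(z_i;\cdot),\qquad m_u(x)=\int(1+|p|^2)\pi_u\,dp,\qquad h_u(x)=\int\Big(\pi_u\log\frac{\pi_u}M-\pi_u+M\Big)dp .
\]

\begin{lemma}\label{lem:macro}
We have $\EE\int_{\delta'}^\delta\int_\XX h_u\,dx\,du\le C\delta s^2+o(1)$.
\end{lemma}
\begin{proof}
Write $\mathsf H(f|f')=\int(f\log(f/f')-f+f')$ for densities on $\XX\times\RR^d$. Let $\mu_N$ be the empirical measure of the $z_i$. By Proposition~\ref{prop:ent} and~\eqref{H}, any sequence $N,T\to\infty$ has a subsequence along which $(L_t,\mu_N)$ converges in law to some $(L,\mu)$. For bounded continuous $b_1,\dots,b_J$, \eqref{entineq} gives
\[
\EE\max_j\Big(\int b_j\,d\mu_N-\log\int e^{b_j}M\Big)\le\frac{\langle H\rangle+\log J}N .
\]
Pass to the limit, and then let $J\to\infty$ along a sequence that realizes the variational formula for entropy. We get $\EE\,\mathsf H(\mu|M)\le Cs^2$. In particular $\mu$ is almost surely absolutely continuous.

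The integral in the lemma is a bounded function of $(L_t,\mu_N)$, continuous at absolutely continuous measures. So its mean converges to the mean of the same expression computed from $\mu$. Let $\mu^R$ be the restriction of $\mu$ to $|p|\le R$, and let $\pi_u$ now denote the image of $\mu^R$ under $k_u$. Since $\mathsf H$ decreases under Markov kernels,
\[
\mathsf H(\pi_u|M_u)\le\mathsf H(\mu^R|M)\le\mathsf H(\mu|M)+Cs^2 .
\]
Young's inequality $ab\le(a\log a-a+1)+(e^b-1)$, with $a=\pi_u/M_u$ and $b=\log(M_u/M)$, gives
\[
\mathsf H(\pi_u|M)\le2\,\mathsf H(\pi_u|M_u)+\int M_u^2/M-1\le2\,\mathsf H(\pi_u|M_u)+Cs^2 .\qedhere
\]
\end{proof}

Young's inequality with $a=\pi_u/M$ and $b=(1+|p|^2)/4$ gives $m_u\le4h_u+C$. So there is a constant $K\ge1$ such that $m_u\le8h_u$ wherever $m_u>K$. The function $m_u(x)$ is Lipschitz in $(u,x)$, with a constant independent of $N$, $t$ and the initial state. Fix a grid of boxes in $[\delta',\delta]\times\XX$, independent of these as well, on each of which $m$ oscillates by at most $1$.

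Let $S$ be the union of $[0,\delta']\times\XX$ and of the boxes on which $\sup m>K+1$. It is determined by $t$ and the initial state, and it takes a number of values that does not depend on $N$. Outside $S$ we have $m\le K+1$. By Lemma~\ref{lem:macro},
\begin{equation}\label{S}
\EE\int_{S\cap\{u>\delta'\}}m\,dx\,du\le C\delta s^2+o(1),\qquad\EE|S|\le Cs^3+o(1).
\end{equation}

\subsection{Error decomposition}
Call a particle \emph{flagged} if it is not slow, or if it has a contact and $(\tau_i,x_i(\tau_i))\in S$. A cluster is \emph{bad} if it has at least four particles, or if it has two or three particles and one of them is flagged. Clusters of two or three particles that are not bad are \emph{good pairs} and \emph{good triples}. Let $N_{\rm bad}$ and $N_{\rm tri}$ be the numbers of particles in bad clusters and in good triples.

Write $i\sim j$ if the following three conditions hold: both particles are slow; their free paths are not in contact at time $\delta'$ and next come into contact at a time $\tau_{ij}\le\delta$; and both $(\tau_{ij},x_i^0(\tau_{ij}))$ and $(\tau_{ij},x_j^0(\tau_{ij}))$ lie outside $S$. In that case, let $\hat p_i,\hat p_j$ be the momenta of the isolated interacting pair started from the free states at time $\tau_{ij}$, with the same noise. Set
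\[
X_{ij}=\one\{i\sim j\}\big(g(\hat p_i(\delta))+g(\hat p_j(\delta))-g(p_i^0(\delta))-g(p_j^0(\delta))\big),\qquad X=\sum_{i<j}X_{ij}.
\]
Let $n_i$ be the number of $j$ with $i\sim j$, and let $N_{\rm dou}=\sum_in_i(n_i-1)$. We claim that
\begin{equation}\label{decomp}
|Y-X|\le C(N_{\rm bad}+N_{\rm tri}+N_{\rm dou}).
\end{equation}

Particles without contacts contribute nothing to $Y$. A good pair $\{i,j\}$ satisfies $i\sim j$ and contributes exactly $X_{ij}$. The other contributions to $Y$ total at most $C(N_{\rm bad}+N_{\rm tri})$. It remains to count the pairs $i\sim j$ that are not good pairs. One member of such a pair, say $i$, has a true contact, since otherwise both true paths would be free and would touch. Either $i$ belongs to a bad cluster or a good triple, or it forms a good pair with some $l\neq j$, and then $n_i\ge2$. Use $n_i\le1+n_i(n_i-1)$ in the first case and $n_i\le n_i(n_i-1)$ in the second. There are thus at most $N_{\rm bad}+N_{\rm tri}+2N_{\rm dou}$ such pairs, which proves~\eqref{decomp}.

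\subsection{Bad clusters}

\begin{lemma}\label{lem:bad}
We have $\EE N_{\rm bad}/N\le Cs^2/|\log s|+o(1)$.
\end{lemma}
\begin{proof}
Fix a possible value of $S$, and let $\lambda=\frac18|\log s|$. The variable $e^{\lambda N_{\rm bad}}$ is one term of the sum, over all families of disjoint sets $B$ of particles, of
\[
\prod_Be^{\lambda|B|}\,\one\{B\text{, evolving alone, is a single bad cluster}\}.
\]
Under $\PP'$, given $t$, the factors are independent. So the expectation of the sum is at most the exponential of the sum over all $B$ of the expected factors. By Lemma~\ref{lem:cluster},
\[
\frac1N\log\EE'e^{\lambda N_{\rm bad}}\le\sum_{n\ge4}e^{\lambda n}(C\delta)^{n-1}+Ce^{3\lambda}\big(|S|+\eps+e^{-R^2/8}\big)\le Cs^{5/2}+Cs^{-3/8}|S|+o(1).
\]
Apply~\eqref{entineq} to the finitely many values of $S$. With~\eqref{pathent} and~\eqref{S}, this gives $\lambda\,\EE N_{\rm bad}/N\le Cs^2+o(1)$.
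\end{proof}

\subsection{Double encounters}

\begin{lemma}\label{lem:tri}
We have $\EE(N_{\rm tri}+N_{\rm dou})\le C\delta^2N$.
\end{lemma}
\begin{proof}
Let $y$ be a fixed path with $\dot y=\bar p+Ay$ and $\bar p$ continuous, defined on an interval $J\subset[\delta',\delta]$. Let $l$ be slow. Condition on $p_l^0(\delta')$ and on the later noise. Then $x_l^0(\delta')$ has a density, and changing it translates the later path. By~\eqref{jac} and the area formula, the crossings of the sphere of radius $\eps$ around $y$ by the free path of $l$ have intensity
\[
\eps^{d-1}k_u(z_l;y+\eps\omega,p)\,|(p-\bar p+\eps A\omega)\cdot\omega|\,du\,d\omega\,dp .
\]
Sum over slow $l$, and keep only the crossings at which $l$ is outside $S$. Since $m\le K+1$ there, we obtain for $a\in\{0,1\}$
\begin{equation}\label{rice}
\EE_0\sum_{l}\sum_{\text{crossings}}\big(1+|p_l^0|+|\bar p|\big)^a\le C\int_J\big(1+|\bar p(u)|\big)^{1+a}du .
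\end{equation}
The same bound holds conditionally on $y$ if $y$ is built from the noise of other particles, which are then omitted from the sum.

Given $W_i$, the events $i\sim j$ are independent for different $j$. So~\eqref{rice} with $a=0$ gives
\[
\EE_0[n_i(n_i-1)]\le C\,\EE_0\Big(\int_0^\delta(1+|p_i^0|)\,du\Big)^2\le C\delta^2(1+|p_i(0)|^2).
\]

In a good triple, the earliest contact is between two particles with $i\sim j$. The third particle is free until its first contact, which occurs outside $S$, at a time at least $\tau_{ij}$, with one of the paths of the isolated pair. Condition on $W_i,W_j$, and apply~\eqref{rice} with $a=0$ to these two paths. By~\eqref{lyap}, or its derivative at $\theta=0$, the mean energy of the pair grows at a bounded rate after $\tau_{ij}$. Thus
\[
\EE_0N_{\rm tri}\le C\delta\sum_{i<j}\EE_0\Big[\one\{i\sim j\}\big(1+|p_i^0(\tau_{ij})|+|p_j^0(\tau_{ij})|\big)\Big]\le C\delta^2\sum_i(1+|p_i(0)|^2),
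\]
where the last step is~\eqref{rice} with $a=1$. The moment bound of Proposition~\ref{prop:ent} completes the proof.
\end{proof}

\subsection{Binary collisions}
Put $g_u=P_{\delta-u}g$, and define the symmetric bilinear form
\[
Q_u(f,f')=\frac12\iiint f(p)f'(p_*)\,[g_u]\,(w\cdot\omega)_-\,d\omega\,dp\,dp_* .
\]

\begin{lemma}\label{lem:binary}
Uniformly in $t$ and in the initial state,
\[
\frac{\EE_0X}N=\alpha\int_{S^c}Q_u\big(\pi_u(x,\cdot),\pi_u(x,\cdot)\big)\,dx\,du+o(1).
\]
\end{lemma}
\begin{proof}
It suffices to show that, uniformly over slow $z_i,z_j$,
\begin{equation}\label{pair}
\eps^{1-d}\,\EE_0X_{ij}-2\int_{S^c}Q_u\big(k_u(z_i;x,\cdot),k_u(z_j;x,\cdot)\big)\,dx\,du\to0 .
\end{equation}
Indeed, the lemma follows by summation, the diagonal terms being $O(1/N)$. The data $(L_t,z_i,z_j)$ range over a compact set and $S$ over a finite set. We may therefore assume that the former converge and that the latter is fixed.

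Let $\zeta_i(u)=x_i^0(u)-x_i^0(\delta')$. It depends only on $p_i^0(\delta')$ and on the later noise. Contact at time $u$ in the direction $\omega$ means that
\[
x_i^0(\delta')=x_j^0(\delta')+\zeta_j(u)-\zeta_i(u)+\eps(e^{uA}L_t)^{-1}\omega .
\]
Use this relation to replace $x_i^0(\delta')$ by $(u,\omega)$, and put $w=p_i^0(u)-p_j^0(u)$. By~\eqref{jac}, $\eps^{1-d}\EE_0X_{ij}$ becomes an integral over $(u,\omega)$, over $x_j^0(\delta')$, over the two momenta at time $\delta'$, and over the noise on $[\delta',u]$. The integrand is the product of the two densities $k_{\delta'}$, of $((w+\eps A\omega)\cdot\omega)_-$, and of three bounded factors:
\begin{enumerate}
\item the indicator that both positions are outside $S$;
\item the indicator that there is no contact during $[\delta',u)$;
\item the mean, over the noise after time $u$, of the increment of $g$ in $X_{ij}$.
\end{enumerate}
The Gaussian bounds on $k_{\delta'}$ provide an integrable majorant. We find the almost everywhere limit of each factor on the set $w\cdot\omega<0$.

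The first factor converges to the indicator that $(u,x_j^0(u))\notin S$, since $S$ has a null boundary.

For the second, recall that a random $C^1$ path in dimension $d\ge2$ almost surely avoids a given point if its one-time densities are locally uniformly bounded. To see this, cut a compact time interval into $k$ pieces. If the speed is at most $c$, the path hits the point with probability $O(k\,(c/k)^d)$. Apply this fact to $u'\mapsto(\zeta_i-\zeta_j)(u')-(\zeta_i-\zeta_j)(u)$ on $\XX$, whose values are nondegenerate periodized Gaussians for $u'<u$. For each $\theta>0$, it excludes contacts during $[\delta',u-\theta]$ when $\eps$ is small. For small $\theta$, contacts during $[u-\theta,u)$ are excluded too, because $q_{ij}\cdot\omega$ decreases strictly to $\eps$ on this interval. So the second factor tends to $1$.

For the third, rescale space and time by $\eps$ from the moment of contact. The friction, the noise and the flow disappear in the limit, and the motion converges in probability to the scattering problem of Section~\ref{sec:model}. For almost all data the limiting trajectory exits transversally. So, with probability tending to one, the pair separates within a time $O(\eps)$, with momenta close to $p',p_*'$. The subsequent free paths converge in law, in $C^1$, to free paths that leave a common point with these momenta. The argument used for the second factor, run forward in time, shows that the probability of another contact tends to zero. Hence the third factor tends to
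\[
g_u(p')+g_u(p'_*)-g_u(p)-g_u(p_*)=[g_u].
\]
Dominated convergence and the Chapman--Kolmogorov equation give~\eqref{pair}.
\end{proof}

\subsection{Conclusion of the proof}
The symmetry of $\nu$ gives $Q_u(M,M)=0$. Therefore
\[
Q_u(\pi_u,\pi_u)=\int\pi_u\,\cL g_u\,dp+Q_u(\pi_u-M,\pi_u-M).
\]
By the Cauchy--Schwarz inequality and $(\sqrt a-1)^2\le a\log a-a+1$,
\[
|Q_u(\pi_u-M,\pi_u-M)|\le C\Big(\int(1+|p|)\,|\pi_u-M|\,dp\Big)^2\le C(m_u+1)h_u .
\]
Outside $S$ this is at most $Ch_u$. Inside $S$ we use $|\int\pi_u\cL g_u\,dp|\le Cm_u$. Lemma~\ref{lem:macro}, Lemma~\ref{lem:binary} and~\eqref{S} then give
\[
\frac{\EE X}N=\alpha\int_{\delta'}^\delta\!\!\int_{|p|\le R}\bar f\,P_u\cL g_u\,dp\,du+O(\delta s^2)+o(1).
\]
The second moment of $\bar f$ is bounded. So we can remove the restrictions $|p|\le R$ and $u\ge\delta'$ at a cost $O(\delta/R+\delta')=O(s^3)$. Combining this with~\eqref{balance}, \eqref{decomp} and Lemmas~\ref{lem:bad} and~\ref{lem:tri}, we obtain
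\[
\delta\,\Big|\int\psi_s\bar f\,dp\Big|\le C\Big(\frac{s^2}{|\log s|}+\delta^2+s^3\Big)+o(1).
\]
With $\delta=s|\log s|^{-1/2}$, this is Proposition~\ref{prop:chaos}. The proof of Theorem~\ref{thm:main} is complete. \qed

\section{The steady state and the limiting viscosity are well defined}\label{app:ss}

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
Fix $N$ and $s\le s_0$; constants may now depend on both. The forces are bounded, so the function $|p|^2$ satisfies a geometric drift condition over unit times, uniformly in the starting time.

By Girsanov's theorem, the relative entropy of the free transition law over a unit time with respect to the interacting one is bounded, uniformly in the initial state and time. Fix a bounded box in phase space. For initial momenta in a bounded set, the free density is bounded below on the box. The entropy bound then implies that the interacting density is bounded below on three quarters of the box. Hence any two of these transition laws overlap by a fixed positive amount.

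Under these drift and overlap conditions, the proof of Harris' theorem in~\cite{HM} shows that each unit step contracts differences of probability laws by a fixed factor, in a total variation norm with weight $1+c|p|^2$. As $|\Pi|\le C(1+|p|^2)$, the initial law has no effect on the limits as $T\to\infty$, and Theorem~\ref{thm:main} applies. In the periodic case, the same contraction gives a unique fixed point of the period map and convergence to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ce}]
Monotone convergence follows by exchanging the suprema over $\gamma$ and $g$ in~\eqref{eta}. The iterated limit then follows from Corollary~\ref{cor:ss}, once we know that $\eta_0<\infty$.

Let $\theta$ be the deflection angle of a collision, and for $|w|=r$ put
\[
\sigma(r)=\frac d{d-1}\int\sin^2\theta\,(r^{-1}w\cdot\omega)_-\,d\omega .
\]
For every impact parameter in $(0,1)$ we have $0<\theta<\pi$, and $\theta$ is continuous in $r$. As $r\to0$, the turning radius tends to $1$ and $\theta$ tends to the hard-sphere deflection. As $r\to\infty$, $r^2\theta$ tends to twice the integral of the transverse component of $-\nabla\phi$ along the undeflected line, which is positive. Fatou's lemma gives $\sigma(r)\ge c(1+r)^{-4}$.

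With $w'=p'-p_*'$, conservation of momentum gives $[b]=(b(w')-b(w))/2$. Since $b$ is a harmonic polynomial of degree two, the Funk--Hecke formula gives
\[
\int[b]\,(w\cdot\omega)_-\,d\omega=-\tfrac12|w|\,\sigma(|w|)\,b(w).
\]
Put $J=[b]/(|w|\sigma(|w|))$, which lies in $L^2(\nu)$. By the symmetries of $\nu$ and the identity $\int b(p-p_*)M(p_*)\,dp_*=b(p)$,
\[
\int b\,g\,M=-2\int J\,g(p)\,d\nu=\frac12\int J\,[g]\,d\nu\le\|J\|_{L^2(\nu)}\,\cD(g,g)^{1/2}.
\]
Hence $\eta_0\le\alpha^{-1}\|J\|^2_{L^2(\nu)}<\infty$.
\end{proof}

\end{document}
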